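\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Attractors and degenerate periodic points]{Attractors and degenerate periodic points for partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^2$ partially hyperbolic diffeomorphism with one-dimensional center has either finitely many quasi-attractors or infinitely many periodic points of the same period. The first alternative holds for all the Kupka--Smale ones and for all the real-analytic ones.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
One of the first things one wants to know about a dynamical system is whether its attractors are finite in number. This is so for hyperbolic diffeomorphisms, while Newhouse \cite{n} found locally generic smooth diffeomorphisms with infinitely many sinks. His examples come from homoclinic tangencies, and the program of Palis \cite{pa} leads one to expect finiteness when tangencies are ruled out. The basic nonhyperbolic class without tangencies is that of the partially hyperbolic diffeomorphisms with one-dimensional center.

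In this class finiteness is known under conditions on the sign of the center Lyapunov exponents, by the works of Bonatti--Viana \cite{bv} and Alves--Bonatti--Viana \cite{abv} on physical measures and their successors (see \cite{cm} for a recent one). Viana and Yang \cite{vy} obtained it for an open and dense set of smooth skew products with circle fibers. For the whole class, Crovisier, Potrie and Sambarino \cite{cps} proved that a $C^1$ open and dense set of diffeomorphisms have finitely many quasi-attractors, and the $C^1$ generic theory has lately been carried further in \cite{cp}. Some exceptions must be allowed: the product of a linear Anosov map with a smooth circle diffeomorphism close to the identity can have infinitely many attractors. But the theorem of \cite{cps} is obtained by a $C^1$ perturbation, and it leaves open the problem of what makes a given diffeomorphism exceptional. In particular it does not decide whether a smooth Kupka--Smale diffeomorphism, or a real-analytic one, can be an exception.

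In low dimension there is an answer which needs no perturbation. Ma\~n\'e \cite{ma} showed that the nonrepelling periodic orbits of a $C^2$ one-dimensional map which stay away from the critical points have bounded periods, and Pujals and Sambarino \cite{ps} established the counterpart for $C^2$ surface diffeomorphisms with a dominated splitting. In both cases the nonhyperbolic direction is an extremal one. When it lies between a stable and an unstable direction the attractors are no longer periodic orbits, and the strong unstable holonomies need not be Lipschitz nor respect the stable manifolds.

In this paper we solve the problem for all $C^2$ partially hyperbolic sets with one-dimensional center, in any dimension. We show that the degeneracy seen in the product example, namely infinitely many periodic points of one period, is present whenever there are infinitely many attractors. The precise statement requires some definitions.

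Throughout, $f$ is a diffeomorphism of a closed Riemannian manifold $M$. A compact invariant set $\Lambda$ is {\em partially hyperbolic with one-dimensional center} if there are a continuous invariant splitting
$$
T_\Lambda M=E^s\oplus E^c\oplus E^u,\qquad \dim E^c=1,
$$
into bundles of constant dimension, and $l\geq1$, such that
$$
\|Df^lv^s\|<\min\{1,\|Df^lv^c\|\}\leq\max\{1,\|Df^lv^c\|\}<\|Df^lv^u\|
$$
for all $x\in\Lambda$ and all unit vectors $v^\sigma\in E^\sigma_x$. The main case is $\Lambda=M$. No integrability or orientability of the bundles is assumed.

A nonempty compact invariant set is {\em Lyapunov stable} if it has a basis of open neighborhoods $U$ with $f(U)\subset U$. It is a {\em quasi-attractor} if it is chain transitive and has a basis of open neighborhoods with $f(\overline U)\subset U$. It is an {\em attractor} if it is transitive and equals $\bigcap_{n\geq0}f^n(U)$ for an open set with $f(\overline U)\subset U$. Attractors are quasi-attractors, quasi-attractors are Lyapunov stable, and distinct quasi-attractors are disjoint.

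\begin{maintheorem}
Let $\Lambda$ be a partially hyperbolic set with one-dimensional center of a $C^2$ diffeomorphism $f$. For every family of pairwise disjoint Lyapunov stable sets contained in $\Lambda$ there is $m\geq1$ such that all but finitely many members of the family contain a fixed point of $f^m$.

In particular, either $\Lambda$ contains finitely many quasi-attractors or some iterate of $f$ has infinitely many fixed points in $\Lambda$.
\end{maintheorem}

\begin{corollary}
Such a set $\Lambda$ contains finitely many quasi-attractors, and so finitely many attractors, in each of the following cases:
\begin{enumerate}
\item all the periodic points in $\Lambda$ are hyperbolic;
\item $M$ and $f$ are real-analytic.
\end{enumerate}
\end{corollary}

Indeed, in the first case $\Lambda\cap Fix(f^m)$ is compact and discrete. In the second case $Fix(f^m)$ is a compact analytic set, so it has finitely many connected components \cite{lo}. If $U$ is open and $f(\overline U)\subset U$, then $U\cap Fix(f^m)=\overline U\cap Fix(f^m)$. Hence a quasi-attractor contains every component that it meets, and only finitely many quasi-attractors meet $Fix(f^m)$.

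The first case covers every $C^2$ Kupka--Smale diffeomorphism, and thus a residual set in each $C^r$ topology, $2\leq r\leq\infty$. The second has no exceptional set at all. We make no claim about the size of the basins.

The proof starts from the idea used by Morales \cite{m} for star flows: unstable discs of uniform size lie inside the attractors, so if attractors accumulate these discs have to cross stable manifolds which they are forbidden to meet. Here the forbidden stable manifolds are those of one attractor of the sequence. They form topological hypersurfaces (a geometry also exploited in \cite{cps}) which cut the other attractors into thin pieces. The new step is to use these pieces to select, in a continuous and invariant way, one point in each unstable disc. The selected set has no strong unstable connections and so, much as in Bonatti--Crovisier \cite{bc}, it is one-dimensional modulo stable manifolds. On it we run a distortion argument in the tradition of Schwartz \cite{s} and Ma\~n\'e \cite{ma} (see also \cite{ms}). Apart from the strong stable manifold theorem, the proof is self-contained.

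\section{Proof}

\noindent
Write $c(x)=\|Df|E^c_x\|$. A Lyapunov stable set of $f$ is also one of every positive iterate, so we may replace $f$ by an iterate and assume that
\begin{equation}\label{rates}
\|Df|E^s_x\|\leq\tfrac1{10}\min\{1,c(x)\},\qquad
\|(Df|E^u_x)^{-1}\|^{-1}\geq10\max\{1,c(x)\}
\end{equation}
on $\Lambda$. Fix $K\geq10$ bounding $\|Df\|$ and $\|Df^{-1}\|$, and put $\eta=10^{-6}K^{-2}$. We use the strong stable manifold theorem \cite{hps} in the following form.

\begin{lemma}\label{hps}
Through each $x\in\Lambda$ there are $C^1$ discs $W^s_{loc}(x)$ and $W^u_{loc}(x)$, tangent at $x$ to $E^s_x$ and $E^u_x$, which vary continuously with $x$ in the $C^1$ topology. The map $f$ contracts $W^s_{loc}(x)$ into $W^s_{loc}(f(x))$, and $f^{-1}$ contracts $W^u_{loc}(x)$ into $W^u_{loc}(f^{-1}(x))$. Two discs of the same kind meet in a relatively open set. If the backward orbit of $z$ stays close enough to that of $x$ and
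$$
\sup_{k\geq1}\ d(f^{-k}(z),f^{-k}(x))\prod_{j=1}^k5\max\{1,c(f^{-j}(x))\}<\infty,
$$
then $z\in W^u_{loc}(x)$.
\end{lemma}

A {\em $u$-set} is a nonempty compact invariant subset of $\Lambda$ which contains $W^u_{loc}(x)$ for each of its points $x$. A Lyapunov stable set $Q$ contains every point $z$ with $d(f^{-k}(z),Q)\to0$, because such a point belongs to all forward invariant neighborhoods of $Q$. Thus the Lyapunov stable sets in $\Lambda$ are $u$-sets.

Let $s=\dim E^s$ and $u=\dim E^u$. We write $v=(v^s,v^c,v^u)\in\R^s\times\R\times\R^u$, and $v^{cs}$, $v^{cu}$, $v^{su}$ for the pairs of components. The norm $|\cdot|$ is the maximum of the Euclidean norms of the components, and $B(r)$ is the closed ball of radius $r$ about $0$. We say that $v$ is
$$
\mbox{a {\em $u$-vector} if }|v^u|=|v|,\quad
\mbox{a {\em $cu$-vector} if }|v^{cu}|=|v|,\quad
\mbox{{\em central} if }|v^c|=|v|.
$$
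A $cu$-vector which is not a $u$-vector is central.

For $p\in\Lambda$ choose a linear map $I_p$ taking the three factors isometrically onto $E^s_p,E^c_p,E^u_p$, and consider the chart $\varphi_p(v)=\exp_p(\epsilon I_pv)$, $v\in B(10K)$. When the chart is understood we identify points with their coordinates. A {\em chart map} is a map $F=\varphi_q^{-1}\circ f\circ\varphi_p$, considered on $B(3)$, which sends some point of $B(1)$ into $B(1)$. Since $f$ is $C^2$ and the splitting is uniformly continuous, we can fix $\epsilon>0$ so small that the following hold in all charts.

\begin{itemize}
\item For $x\in\Lambda\cap B(5)$ and $\sigma=s,u$, the set $W^\sigma_{loc}(x)\cap B(10K)$ is the graph of an $\eta$-Lipschitz map defined on the ball of radius $10K$ of $\R^\sigma$. We call it the {\em stable} or {\em unstable graph} of $x$. Two graphs of the same kind are equal or disjoint.
\item A chart map $F$ satisfies $\|D^2F\|\leq\eta$. For each $x\in\Lambda\cap B(3)$, the derivative $DF$ is everywhere $\eta$-close to a block diagonal matrix whose blocks are, up to isometries, the restrictions of $Df$ to $E^s_x,E^c_x,E^u_x$. The same is true with $f^{-1}$ in place of $f$.
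\item For $x\in\Lambda\cap B(10K)$ there is a linear form $\ell_x$, depending on the chart, such that $|\ell_x(v)-v^c|\leq\eta|v|$ and $\epsilon|\ell_x(v)|$ is the length of the $E^c_x$-component of the vector $D\varphi_p(x)v$.
\end{itemize}

We also take $\epsilon$ so small that points in a common chart are close enough for Lemma \ref{hps}. By the last property,
$$
\ell_{f(x)}\circ DF(x)=\beta(F,x)\,\ell_x\quad\mbox{ with }\quad\beta(F,x)=\pm c(x).
$$
The first two properties and (\ref{rates}) give the usual cone estimates. Namely, for $a,b\in B(3)$, $x\in\Lambda\cap B(3)$, $v=b-a$ and $v'=F(b)-F(a)$:
\begin{enumerate}
\item[(i)] $|v'|\leq2K|v|$;
\item[(ii)] if $v$ is a $u$-vector then so is $v'$, and $|v'|\geq5\max\{1,c(x)\}|v|$;
\item[(iii)] if $v$ is a $cu$-vector then so is $v'$, and $|v'|\geq\frac12c(x)|v|$;
\item[(iv)] if $a,b$ lie on one stable graph, then $|v'|\leq\frac15\min\{1,c(x)\}|v|$.
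\end{enumerate}

The bound on the second derivatives is used only in the next two lemmas.

\begin{lemma}\label{dist}
Let $x_k,a_k,b_k\in B(3)$, $0\leq k\leq n$, be three orbits under consecutive chart maps $F_0,\dots,F_{n-1}$, with $x_0\in\Lambda$. Suppose that all the vectors $v_k=b_k-a_k$ are nonzero and central, and that $\rho_k=\max\{|a_k-x_k|,|b_k-x_k|\}$ satisfies $\sum_{k<n}\rho_k\leq10$. Then
$$
0.9\leq\frac{v_n^c}{v_0^c\prod_{k<n}\beta(F_k,x_k)}\leq1.1.
$$
\end{lemma}

\begin{proof}
We have $|v_{k+1}-DF_k(x_k)v_k|\leq\eta\rho_k|v_k|$. Since $v_k$ is central and $c(x_k)\geq1/K$, this gives
$$
\ell_{x_{k+1}}(v_{k+1})=\beta(F_k,x_k)\,\ell_{x_k}(v_k)\,(1+\theta_k),\qquad|\theta_k|\leq2K\eta\rho_k.
$$
Multiply these identities, and use $\sum|\theta_k|\leq20K\eta$ and $|\ell_{x_k}(v_k)/v_k^c-1|\leq\eta$.
\end{proof}

\begin{lemma}\label{cross}
Let $C\geq1$. In a family of pairwise disjoint Lyapunov stable sets contained in $\Lambda$, only finitely many members contain a point $x$ with
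\begin{equation}\label{summable}
\sum_{k\geq0}\|Df^{-k}|E^c_x\|\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Let $x$ satisfy (\ref{summable}), and put $D_k=\|Df^{-k}|E^c_x\|$ and $\gamma_k=D_{k+1}/D_k$. In the charts centered at $f^{-k}(x)$ and $f^{-k-1}(x)$, the map $f^{-1}$ reads $G_k=\Phi_k+R_k$. Here $\Phi_k$ is linear and block diagonal, and
$$
\|(\Phi_k^s)^{-1}\|\leq\frac1{10\gamma_k},\qquad\|\Phi_k^{cu}\|\leq\gamma_k,\qquad|R_k(v)|\leq\gamma_k|v|^2.
$$
Define $r_0=1/(3C)$ and $r_{k+1}=\gamma_kr_k(1+r_k)$. Since $r_k\leq r_0D_k\exp(\sum_{j<k}r_j)$, induction gives $r_k\leq3r_0D_k$. In particular $r_k\leq1$ and $r_k\to0$.

Let $x'\in\Lambda\cap\varphi_x(B(r_0/2))$. Its stable graph is given by a map $\psi$ with $|\psi(v^s)|\leq r_0$ for $|v^s|\leq r_0$. For $n\geq1$ consider the map $(v_k)\mapsto(w_k)$ defined on $B(r_0)\times\dots\times B(r_n)$ by $w_0^{cu}=\psi(v_0^s)$, $w_n^s=0$ and
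$$
w_{k+1}^{cu}=G_k(v_k)^{cu},\qquad w_k^s=(\Phi_k^s)^{-1}\big(v_{k+1}^s-R_k(v_k)^s\big),\qquad0\leq k<n.
$$
The bounds above show that it sends the product into itself, so it has a fixed point by Brouwer's theorem. A fixed point is an orbit segment of $f^{-1}$ starting on the stable graph of $x'$. Letting $n\to\infty$ we obtain $z\in W^s_{loc}(x')$ with $d(f^{-k}(z),f^{-k}(x))\to0$.

If $x$ and $x'$ lie in members $Q$ and $Q'$ of the family, then $z\in Q$ and $\omega(z)\subset Q\cap Q'$, so $Q=Q'$. Hence points satisfying (\ref{summable}) in different members are uniformly separated, and the lemma follows by compactness.
\end{proof}

From now on we fix an infinite sequence $Q_1,Q_2,\dots$ of pairwise disjoint Lyapunov stable sets in $\Lambda$. We first set one of them aside to serve as a barrier for the others.

\begin{lemma}\label{barrier}
After passing to a subsequence, there are $u$-sets $A_n\subset Q_n$ and two disjoint $u$-sets $X$ and $P$ such that $X$ contains every $A_n$ and, in every chart, each point of $X\cap B(1)$ is within $\eta$ of $P$.
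\end{lemma}

\begin{proof}
By Zorn's lemma $Q_n$ contains a $u$-set $A_n$ which is minimal for inclusion. We may assume that $A_n$ converges in the Hausdorff metric. The limit $A_\infty$ is a $u$-set.

We claim that if $A_\infty$ meets some $Q_j$ then $A_\infty\subset Q_j$. Let $U,V$ be forward invariant open neighborhoods of $Q_j$ with $\overline V\subset U$. For large $n$ there is $x\in A_n\cap V$, and then $\omega(x)\subset A_n\cap U$. The global strong unstable manifolds of the points of $\omega(x)$ lie in $A_n$. They also lie in $U$, because the backward orbits of their points enter $U$. The closure of their union is a $u$-set, so it equals $A_n$. Thus $A_\infty\subset\overline U$, and the claim follows because $U$ can be arbitrarily small.

Consequently $A_\infty$ meets at most one $Q_j$. For a large $n_0$ we take $P=A_{n_0}$ and $X=A_\infty\cup\bigcup_{n>n_0}A_n$, and we discard the first $n_0$ terms.
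\end{proof}

Choose finitely many charts $\varphi_1,\dots,\varphi_N$ such that the sets $\varphi_i(B(\eta))$ cover $X$. Consider in the $i$-th chart a point $x\in X\cap B(1/2)$ with $x^u=0$. The part of its unstable graph lying over the closed unit ball of $\R^u$ is called a {\em plaque}, with {\em center} $x$. Let $X_i\subset X$ be the union of these plaques. For $x\in X_i$, the part of the stable graph of $x$ lying over the closed unit ball of $\R^s$ is called its {\em leaf}. The union $N_i$ of these leaves is a compact subset of $B(2)$.

\begin{prop}\label{pieces}
Each $N_i$ has a finite partition into nonempty compact sets, on each of which the coordinate $v^c$ oscillates by at most $60\eta$.
\end{prop}

\begin{proof}
It suffices to show that the oscillation on each connected component $Z$ of $N_i$ is at most $50\eta$. Indeed, $Z$ has arbitrarily small open and closed neighborhoods in $N_i$, and a finite cover by such sets yields the partition.

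Suppose that the oscillation on $Z$ is larger, and take a point of $Z$ at which $v^c$ is halfway between its extreme values. Its $c$-coordinate is within $3\eta$ of that of the center of a plaque. So Lemma \ref{barrier} gives $q\in P\cap B(1)$ such that $Z$ has points with $v^c<q^c-20\eta$ and points with $v^c>q^c+20\eta$.

For $w=(w^s,w^u)$ with $|w|\leq4$, take the point of the unstable graph of $q$ with $u$-coordinate $w^u$. It belongs to $P$. Let $H(w)$ be the point of its stable graph with $s$-coordinate $w^s$. Then $H$ is continuous and
$$
|H(w)-(w^s,q^c,w^u)|\leq11\eta.
$$
The forward orbits of the points $H(w)$ approach $P$, whereas those of the points of $Z$ approach $X$. Hence the compact image of $H$ misses a connected open neighborhood of $Z$. In this neighborhood we find a path $\gamma:[0,1]\to B(3)$ with $\gamma(0)^c<q^c-20\eta$ and $\gamma(1)^c>q^c+20\eta$.

Let $[\,\cdot\,]$ be the nearest point projection of $\R$ onto $[0,1]$. The map
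$$
(w,t)\mapsto\big(w-H(w)^{su}+\gamma(t)^{su},\ [\,t+H(w)^c-\gamma(t)^c\,]\big)
$$
sends $\{|w|\leq4\}\times[0,1]$ into itself, so it has a fixed point $(w,t)$. The inequalities for the ends of $\gamma$ exclude $t=0$ and $t=1$. Therefore $H(w)=\gamma(t)$, a contradiction.
\end{proof}

We call these sets {\em pieces}, and we fix $\delta_1\in(0,1)$ smaller than the distance between any two distinct pieces of the same $N_i$. Being connected, each plaque and each leaf lies in a single piece. It follows that every piece contains a plaque.

For each piece $E$ of $N_i$ choose the center $x_E$ of a plaque in $E$, and an index $j=j(E)$ with $f(x_E)\in\varphi_j(B(\eta))$. Put $F_E=\varphi_j^{-1}\circ f\circ\varphi_i$. If $D\subset E$ is any plaque and $x$ is its center, the three components of $x-x_E$ have norms at most $1$, $60\eta$ and $0$. Hence
\begin{equation}\label{center}
|F_E(x)|\leq\tfrac1{10}+60K\eta+2\eta\leq\tfrac14.
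\end{equation}
So the unstable graph of $F_E(x)$ contains a plaque $D'$ of the $j$-th chart. By (ii), $F_E$ sends the boundary of $D$ to distance at least $5$ from $F_E(x)$. Therefore
\begin{equation}\label{cover}
F_E(D)\supset D'.
\end{equation}

For a pair $y=(x,i)$ with $x\in X_i$, let $E$ be the piece of $N_i$ containing $x$, and put
$$
T(y)=(f(x),j(E)).
$$
We call $i$ the {\em label} of $y$ and $E$ its piece. Let $Y$ be the set of pairs on which $T$ can be iterated indefinitely, that is, such that $T^k(y)=(x_k,i_k)$ satisfies $x_k\in X_{i_k}$ for all $k\geq0$. Since the pieces are compact and disjoint, $Y$ is compact and $T:Y\to Y$ is continuous.

By (\ref{cover}) and a nested intersection, every plaque carries a point of $Y$. Each $A_n$ meets some $\varphi_i(B(\eta))$, and so contains a plaque. Therefore
$$
Y_n=\bigcap_{k\geq0}T^k\big(\{(x,i)\in Y:x\in A_n\}\big)
$$
is a nonempty compact set with $T(Y_n)=Y_n$.

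For $y=(x,i)\in Y$ with piece $E$, let $L(y)$ be the leaf of $x$ in the $i$-th chart, and let $\pi(y)$ be the point of $L(y)$ with zero $s$-coordinate. We also write
$$
\beta(y)=\beta(F_E,x),\qquad\beta_k(y)=\prod_{j<k}\beta(T^j(y)),
$$
so that $|\beta_k(y)|=\|Df^k|E^c_x\|$. From (\ref{center}), (ii) and $|F_E(x)^u|\leq1$ we get $|x^u|\leq\frac14$. From (iv) and $|F_E(x)^s|\leq\frac12+\eta$ we see that $F_E(L(y))$ lies over the unit ball of $\R^s$. Thus
\begin{equation}\label{leaf}
L(y)\subset\{|v^u|\leq\tfrac12\},\qquad F_E(L(y))\subset L(T(y)).
\end{equation}
For $a\in L(y)$ we denote by $a_k\in L(T^k(y))$ its $k$-th iterate. By (iv), two points of $L(y)$ are at distance at most $2\cdot5^{-k}$ after $k$ iterates. We shall repeatedly use the following remark: if $y,y'$ have the same label and their leaves come within $\delta_1$ of each other, then they have the same piece, and so $T(y),T(y')$ have the same label.

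The next lemma says that the unstable direction has disappeared from $Y$.

\begin{lemma}\label{nou}
There is $\delta_2\in(0,\delta_1]$ with the following property. If $y,y'\in Y$ have the same label, $a\in L(y)$, $b\in L(y')$ and $0<|b-a|\leq\delta_2$, then $b-a$ is not a $u$-vector.
\end{lemma}

\begin{proof}
First let $y=(x,i)$ and $y'$ have the same label, and suppose that $L(y')$ meets the unstable graph of $x$ at a point $z$. We claim that $z=x$. By (\ref{leaf}), $z$ lies in the plaque through $x$. So $y$ and $y'$ have the same piece, and $T(y)$, $T(y')$, $f(z)$ are in the same situation as $y$, $y'$, $z$. By induction $f^k(z)$ lies in the plaque through $f^k(x)$ for all $k\geq0$, and (ii) forces $z=x$.

Now suppose that there are $y,y',a,b$ as in the statement for which $b-a$ is an arbitrarily small nonzero $u$-vector. Iterate up to the first time $k$ at which $|b_k-a_k|>\delta_1$. The labels of $T^j(y)$ and $T^j(y')$ agree for $j\leq k$. By (i) and (ii), $k$ is finite and tends to infinity as $|b-a|\to0$. Writing $T^k(y)=(x_k,i_k)$ we have $|a_k-x_k|\leq2\cdot5^{-k}$ and, by (ii),
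$$
|b_{k-l}-a_{k-l}|\prod_{j=1}^l5\max\{1,c(f^{-j}(x_k))\}\leq|b_k-a_k|\leq4,\qquad1\leq l\leq k.
$$
Pass to a limit of $(T^k(y),T^k(y'),b_k)$. We obtain two elements $(\bar x,i)$ and $\bar y'$ of $Y$ with the same label, and a point $z\in L(\bar y')$ with $|z-\bar x|\geq\delta_1$. By the last inequality and Lemma \ref{hps}, $z$ lies on the unstable graph of $\bar x$. This contradicts the claim.
\end{proof}

It follows that the distance between two nearby leaves hardly depends on where it is measured. This is a variant of the classical regularity of stable holonomies inside center-stable manifolds (cf. \cite{psw}).

\begin{lemma}\label{hol}
There is $\delta_3\in(0,\delta_2]$ with the following property. Let $y,y'\in Y$ have the same label, and let $a,a'\in L(y)$ and $b,b'\in L(y')$ be such that $v=b-a$ and $v'=b'-a'$ are $cu$-vectors. If $0<|v|\leq\delta_3$, then both vectors are central and $\frac12\leq(v')^c/v^c\leq2$.
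\end{lemma}

\begin{proof}
Two distinct points of one leaf never differ by a $cu$-vector. So the two leaves are distinct, hence disjoint, and $v'\neq0$. For the same reason $\omega=\max\{|v|,|v'|\}$ tends to $0$ uniformly as $\delta_3\to0$. Otherwise, by compactness of $Y$, we would find two leaves which meet, hence coincide, and are joined by a nonzero $cu$-vector.

Put $v_j=b_j-a_j$, $v_j'=b_j'-a_j'$ and $\mu_j=\max\{|v_j|,|v_j'|\}$. Iterate up to the first time $k\geq0$ at which $|a_k-a_k'|\leq\mu_k$. For $j<k$ we have $\mu_j<2\cdot5^{-j}$, so (i) gives
$$
\mu_j\leq\min\{(2K)^j\omega,\ 20K\cdot5^{-j}\}\qquad\mbox{for }j\leq k.
$$
If $\delta_3$ is small, the right-hand side is at most $\delta_2$ for all $j$. Thus, inductively, the labels agree up to time $k$, and $v_j,v_j'$ are central by (iii) and Lemma \ref{nou}. The time $k$ is finite because, by (iii) and (iv), the quotient $|a_j-a_j'|/|v_j|$ is multiplied by at most $2/5$ at each step.

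At time $k$ we have $v_k-v_k'=(b_k-b_k')-(a_k-a_k')$. The two terms are chords of leaves, of norms at most $3\mu_k$ and $\mu_k$. Hence $|v_k^c-(v_k')^c|\leq4\eta\mu_k$, and $(v_k')^c/v_k^c$ is within $5\eta$ of $1$. Finally, Lemma \ref{dist} applies to both pairs of orbits, along the orbit of $y$, with $\rho_j\leq4\cdot5^{-j}$. Dividing the two conclusions gives the result.
\end{proof}

We can now treat $T$ as a one-dimensional map with derivative $\beta$. Put $\alpha=\delta_3/(3K)$.

\begin{prop}\label{schwartz}
Let $y,y'\in Y$ have the same label, let $n\geq0$, and suppose that
$$
0<|\pi(y')-\pi(y)|\sum_{k=0}^n|\beta_k(y)|\leq\alpha.
$$
Then, for $0\leq k\leq n$, the labels of $T^k(y)$ and $T^k(y')$ agree, the vector $\Delta_k=\pi(T^k(y'))-\pi(T^k(y))$ is central, and both numbers
$$
\frac{\Delta_k^c}{\beta_k(y)\Delta_0^c}\quad\mbox{ and }\quad\frac{\Delta_k^c}{\beta_k(y')\Delta_0^c}
$$
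belong to $[\frac13,3]$.
\end{prop}

\begin{proof}
Let $a=\pi(y)$, $b=\pi(y')$ and $v_k=b_k-a_k$. We show by induction on $k\leq n$ that the labels agree at time $k$, that $v_k$ is central, and that
\begin{equation}\label{ind}
\frac{v_k^c}{\beta_k(y)v_0^c},\ \frac{v_k^c}{\beta_k(y')v_0^c}\in[0.9,1.1].
\end{equation}
For $k=0$ this follows from Lemma \ref{nou}, since $v_0^s=0$. Assume it up to time $k<n$. Then $\sum_{j\leq k}|v_j|\leq1.1\alpha$. So the labels agree at time $k+1$, and $|v_{k+1}|\leq2.2K\alpha\leq\delta_3$. By (iii) and Lemma \ref{nou}, $v_{k+1}$ is central. For $j\leq k$ the points $a_j,b_j$ are within $2\cdot5^{-j}+|v_j|$ of the base points of both $T^j(y)$ and $T^j(y')$. Lemma \ref{dist}, applied along either orbit, gives (\ref{ind}) at time $k+1$.

The vector $\Delta_k$ has zero $s$-component and joins the same two leaves as $v_k$. We conclude by Lemma \ref{hol}.
\end{proof}

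The following alternative is the heart of the proof.

\begin{prop}\label{key}
There is $C\geq1$ such that, for every $n$, one of the following holds:
\begin{enumerate}
\item[(v)] $A_n$ contains a point satisfying (\ref{summable});
\item[(vi)] there are $y\in Y_n$ and $m\geq1$ with $T^m(y)=y$,
$$
\sum_{k=0}^m|\beta_k(y)|\leq C\quad\mbox{ and }\quad|\beta_m(y)|\geq\frac1C.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose the piece of some element of $Y_n$. Among the elements of $Y_n$ with this label and piece, let $y_0=(x_0,i_0)$ maximize $\pi(\cdot)^c$. Let $y_k=(x_k,i_k)\in Y_n$ be any backward orbit of $y_0$, so that $T(y_{k+1})=y_k$. Let $\sigma_k$ be the sign of $\beta_k(y_k)$, and put
$$
D_k=\|Df^{-k}|E^c_{x_0}\|=\frac1{|\beta_k(y_k)|},\qquad S_k=D_0+\dots+D_k,\qquad g_k=\alpha\frac{D_k}{S_k}.
$$

We claim that there is a gap of size $g_k$ on one side of $y_k$. More precisely, there is no $y'\in Y_n$ with label $i_k$ such that $\Delta=\pi(y')-\pi(y_k)$ satisfies
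\begin{equation}\label{gap}
|\Delta|\leq g_k\quad\mbox{ and }\quad\sigma_k\Delta^c>0.
\end{equation}
Indeed, $\sum_{j=0}^k|\beta_j(y_k)|=S_k/D_k$, so Proposition \ref{schwartz} would apply to $y_k$ and $y'$ up to time $k$. Then $T^k(y')\in Y_n$ would have label $i_0$, and $\pi(T^k(y'))-\pi(y_0)$ would have positive $c$-component and norm at most $3\alpha\leq\delta_1$. This contradicts the choice of $y_0$.

Suppose that the pairs $(i_k,\pi(y_k))$, $0\leq k<m$, are distinct. Fix a finite partition of $B(2)$, independent of $n$, into cells of diameter at most $\alpha$. Sort the indices $k<m$ into groups according to $i_k$, $\sigma_k$ and the cell of $\pi(y_k)$. Two points $\pi(y_k)$ from one group differ by a nonzero central vector, by Lemma \ref{nou}. Since (\ref{gap}) is impossible, the intervals with endpoints $\pi(y_k)^c$ and $\pi(y_k)^c+\sigma_kg_k$ are pairwise disjoint within each group. They all lie in $[-3,3]$. Therefore
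$$
\sum_{k<m}\frac{D_k}{S_k}\leq C_1,
$$
where $C_1$ depends only on $\alpha$, $N$ and the number of cells. Moreover $D_k\leq KD_{k-1}$, whence $S_k\leq(K+1)S_{k-1}$ and
$$
\log\frac{S_k}{S_{k-1}}\leq\frac{D_k}{S_{k-1}}\leq(K+1)\frac{D_k}{S_k}.
$$
As $S_0=1$, we obtain
\begin{equation}\label{sum}
S_{m-1}\leq C_2:=e^{(K+1)C_1}.
\end{equation}
If all the pairs $(i_k,\pi(y_k))$, $k\geq0$, are distinct, this gives (v) for any $C\geq C_2$.

Otherwise let $m$ be the first index whose pair repeats an earlier one. Two elements of $Y$ with the same label and leaf have images with the same label and leaf. So the repeated pair is that of $y_0$, and $f^m$ contracts $L(y_0)$ into itself. The iterates $T^{jm}(y_0)$ converge to some $y\in Y_n$ with $T^m(y)=y$. For $0\leq k\leq m$, the element $T^{m-k}(y)$ has the same label and leaf as $y_k$. We may therefore replace $y_0$ by $y$, and $(y_k)$ by the periodic backward orbit of $y$. Then (\ref{sum}) holds for this orbit, and in addition $D_{k+m}=D_kD_m$.

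If $D_m\leq\frac12$, then $\sum_{k\geq0}D_k\leq2C_2$. If $D_m>\frac12$, then
$$
\sum_{k=0}^m|\beta_k(y)|=\frac{S_m}{D_m}\leq1+2C_2,\qquad|\beta_m(y)|=\frac1{D_m}\geq\frac1{KC_2}.
$$
The proposition follows with $C=KC_2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that the conclusion fails for some family. Then we can choose distinct members $Q_n$ such that $Q_n$ contains no fixed point of $f^{n!}$. In particular, for each $m$, only finitely many $Q_n$ contain a fixed point of $f^m$. This last property is kept by subsequences and by iterates of $f$, and we apply the preceding construction to the sequence $(Q_n)$.

By Lemma \ref{cross}, alternative (v) of Proposition \ref{key} holds for only finitely many $n$. For the other indices we obtain $y_n\in Y_n$ and $m_n\geq1$ as in (vi). The base point of $y_n$ is a fixed point of $f^{m_n}$ in $Q_n$, so $m_n\to\infty$. Passing to a subsequence and renumbering, we may assume that $m_1<m_2<\cdots$, that all the $y_n$ have the same label, and that the points $\pi(y_n)$ are within $\alpha/C$ of each other. These points are distinct, because their forward orbits approach the disjoint sets $Q_n$.

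For $l<n$, Proposition \ref{schwartz} applies to $y=y_l$ and $y'=y_n$ up to time $m_l$. Comparing its two quotients we get
$$
|\beta_{m_l}(y_n)|\geq\frac19|\beta_{m_l}(y_l)|\geq\frac1{9C}.
$$
Hence
$$
C\geq\sum_{k=0}^{m_n}|\beta_k(y_n)|\geq\sum_{l<n}|\beta_{m_l}(y_n)|\geq\frac{n-1}{9C}
$$
for every $n$, which is absurd. This proves the first assertion. The second follows by applying it to the family of quasi-attractors contained in $\Lambda$.
\end{proof}

\end{document}
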